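\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=28mm]{geometry}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{subsection}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\shom}{\mathop{\mathcal{H}om}\nolimits}
\newcommand{\Con}{\mathrm{Con}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\UU}{\mathcal{U}}

\begin{document}
\title{A local theory of arithmetic $\mathscr{D}$-modules\\ over excellent schemes}
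\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a $p$-adic six functor formalism, with duality and a holonomic t-structure whose heart has finite length, over local bases of characteristic $p$ and of any dimension, including all complete noetherian local rings. In particular, the local category predicted by Abe exists. On the way, we prove for arithmetic $\mathscr{D}$-modules the analogues of Gabber's finiteness and duality theorems and of Nori's theorem.
\end{abstract}

\section*{Introduction}

Let $k$ be a perfect field of characteristic $p>0$. One can study an $\ell$-adic sheaf near a point by passing to the henselian or the complete local ring, since the six functors remain available over such a base. Our purpose is to make this possible for arithmetic $\mathscr{D}$-modules.

There is an obvious attempt: write a scheme $X$ as a limit of varieties, and let $D(X)$ be the inductive limit of the categories of holonomic complexes. It meets two obstacles. The first is finiteness. The spectrum of $k[\![x_1,\dots,x_n]\!]$ is a limit of varieties of unbounded dimension along maps which are not smooth, so push-forwards have no evident reason to be constructible. The second is already visible on the henselization $S$ of $\mathbb{G}_{\mathrm m}$ at $t=1$. The class of $dt/t$ survives on every \'etale neighborhood, although $\log t$ converges on the residue disk. Hence the cohomology of $S$ differs from that of its closed point.

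In \cite[\S4]{Ab}, Abe proposed to deal with the second obstacle by computing morphisms at the closed point. For $S$ a henselian local scheme, pro-\'etale over a variety, and $X$ of finite type over $S$, this gives an additive category $\Loc(X/S)$. When $X=S$ is the henselization of a smooth curve, he identified it with Crew's category \cite{Cr2} of holonomic modules on a formal disk. He left open whether $\Loc(X/S)$ is abelian, and predicted that it embeds in the heart of a triangulated category analogous to the $\ell$-adic one \cite[Remark 4.2]{Ab}. We prove this prediction in a stronger form and for more general bases.

Call a local scheme \emph{admissible} if it is the spectrum of a quotient of an excellent regular local $k$-algebra. Abe's bases are admissible, and so are the spectra of complete noetherian local $k$-algebras.

\begin{thmA}
Let $S$ be an admissible local scheme with closed point $i\colon s\to S$. For every separated morphism of finite type $f\colon X\to S$, there are a tensor triangulated category $D_\loc(X/S)$ and a functor $\rho\colon D(X)\to D_\loc(X/S)$, whose image generates it under cones and direct summands, with the following properties.
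\begin{enumerate}
\item $\Hom(\rho F,\rho G)=H^0\bigl(s,i^*f_*\shom(F,G)\bigr)$. If $k(s)$ is finite over $k$, all $\Hom$ spaces of $D_\loc(X/S)$ are finite dimensional.
\item The categories $D_\loc(-/S)$ carry the six functors, and $\rho$ commutes with them. Base change, the projection formula, localization, Poincar\'e duality and biduality hold.
\item There is a bounded self-dual t-structure whose heart $\Hol_\loc(X/S)$ has finite length. For Abe's bases, $\rho$ is t-exact and $\Loc(X/S)$ is a full subcategory of this heart.
\item There is a second bounded t-structure, for which pull-backs and $\otimes$ are exact. The category $D_\loc(X/S)$ is the bounded derived category of its heart $\Con_\loc(X/S)$.
\item Pull-back to the completion of $S$ is fully faithful.
\end{enumerate}
\end{thmA}

The first obstacle is removed by the next result, which is not of a local nature.

\begin{thmB}
Let $\Sigma$ be an excellent regular affine $k$-scheme of finite dimension. For separated $\Sigma$-schemes $X$ of finite type, the categories $D(X)$ are stable under the six functors, and $\omega_X:=(X\to\Sigma)^!\one$ is a dualizing object.
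\end{thmB}

We also answer the question on $\Loc$.

\begin{thmC}
If $S$ is the henselization or the completion of a smooth curve at a closed point, $\Hol_\loc(S/S)$ is equivalent to Crew's category. On the other hand, $\Loc(X/S)$ need not be abelian, even for an elliptic curve $X$ over a henselian trait.
\end{thmC}

Over $k[\![t]\!]$, rigid cohomology was developed by Lazda and P\'al \cite{LP}, and six functor formalisms by Caro \cite{C2} and Liu \cite{Liu}. These concern a base of dimension one, and are built on the bounded Robba ring, whereas Abe's formula leads to the full one. Qin \cite{Q} has constructed six functors on large categories of solid $\mathscr{D}$-modules, on which no holonomicity is imposed. We make no comparison with these theories. Our categories are generated by objects coming from varieties, as in Abe's proposal, and we do not claim that they contain every $F$-isocrystal on a formal scheme.

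In \S\ref{s1} we prove the analogue of Nori's theorem \cite{N}, whose $\ell$-adic version in characteristic $p$ is due to Barrett \cite{Ba}. Following Tubach \cite{T}, we deduce an $\infty$-categorical enhancement and extend it by continuity. In \S\ref{s2} we define $D_\loc$ by means of modules over an algebra $B$, which plays the role of a Milnor ball. The main difficulty is to show that truncations preserve compact modules. This rests on a local monodromy theorem in several variables, proved in \S\ref{s3}. In \S\ref{s4} we combine the same theorem with Gabber's method, in the form given by Cisinski and D\'eglise \cite[\S4.2]{CD} (see also \cite{Ci} for duality), to obtain Theorem B. Theorems A and C are proved in \S\ref{s5} and \S\ref{s6}.

\section{Constructible modules}\label{s1}

\subsection{}\label{conv}
Fix a base tuple $(k,R,K,L)$ as in \cite[1.1]{Ab}, with $L=K$. Schemes are noetherian, separated and over $k$. A \emph{variety} is a scheme of finite type. For a variety $X$, let $D(X)=D^{\mathrm b}(\Hol(X))$ be the category of \cite{A}, \cite{AC2}, and $\one$ its unit. The constituents of its objects admit Frobenius structures, but none is fixed, so we omit Tate twists. We use the six functors of \cite[\S1.1, \S2.3]{A} and the following facts. For (a)--(c), see \cite[\S1.1, \S1.3]{A} and \cite[\S1.3]{AC1}.

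\begin{itemize}
\item[(a)] There is a bounded \emph{constructible} t-structure, with heart $\Con(X)$. Pull-backs, $\otimes$ and finite push-forwards are exact for it, and stalks at closed points are conservative. Degrees refer to this t-structure unless we say ``holonomic'', and $f^m_*:=\mathscr{H}^mf_*$.
\item[(b)] On a smooth variety of dimension $n$, the overconvergent isocrystals of the above type form a rigid tensor subcategory of $\Con(X)\cap\Hol(X)[-n]$. Its objects are called \emph{smooth}. Every object of $\Con(X)$ is smooth on a dense open subscheme of $X_{\mathrm{red}}$.
\item[(c)] For the holonomic t-structure and an immersion $u$, the functor $u^*$ is right exact and $u_*$ is left exact. If $u$ is affine, $u_!$ is exact. Hence restriction to the zero locus of one function lowers holonomic degrees by at most one.
\item[(d)] Let $U$ be the complement of a strict normal crossing divisor in a smooth variety. A smooth object on $U$ is \emph{logarithmic} if it extends to a convergent log-isocrystal with nilpotent residues. If $V$ is smooth on a dense open subscheme of a variety $X$, it becomes logarithmic on a smooth alteration of $X$. This is Kedlaya's theorem \cite{K4}, applied to the constituents of $V$, together with the equivalence of log-extendability and unipotent monodromy \cite[6.4.5]{K1}.
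\end{itemize}

\begin{thm}\label{nori}
For a variety $X$, the realization functor $D^{\mathrm b}(\Con(X))\to D(X)$ is an equivalence.
\end{thm}

\begin{proof}
By \cite[3.1.16]{BBD}, we must show that every $c\colon F\to G[m]$, with $F,G\in\Con(X)$ and $m>0$, is killed by a monomorphism $G\to G'$. We use induction on $d=\dim X$.

Call an open subset \emph{large} if its complement has dimension $<d$. Let $j\colon U\to X$ be large and $V\in\Con(U)$. An \emph{enlargement} of $V$ consists of a large $j'\colon U'\to X$ inside $U$ and a monomorphism $V|_{U'}\to V'$. Any two enlargements are dominated by their amalgamated sum. In the limit over large open subsets, $\Con$ and $\Hol[-d]$ coincide. Since $D=D^{\mathrm b}(\Hol)$, we get:
\begin{equation}\label{generic}
\text{every class $A\to V[m]$, with $A\in\Con(U)$ and $m>0$, dies in an enlargement.}
\end{equation}
This settles $d=0$. Let $d>0$.

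\emph{Claim. Every $V$ has an enlargement such that $j^m_*V\to j'^m_*V'$ is zero for all $m>0$.}

The claim is local on $X$, so we may assume there is a finite map $\nu\colon X\to\mathbb{A}^d$ and that $U$ is the preimage of a dense open subset. If $W$ is a suitable enlargement of $\nu_*V$, the push-out $V'$ of $V\leftarrow\nu^*\nu_*V\to\nu^*W$ is suitable for $V$, because $\nu_*V\to\nu_*V'$ factors through $W$. Thus we may take $X=\mathbb{A}^d$. Shrink $U$, change coordinates, and compactify the last coordinate $t$. We reach the situation where $X=\mathbb{A}^{d-1}\times\mathbb{P}^1$, the object $V$ is smooth, $t$ is invertible on $U$, and $X\setminus U$ is finite over $\mathbb{A}^{d-1}$. Let $\pi\colon X\to\mathbb{A}^{d-1}$ be the projection. For $m>0$ we have an exact sequence
\[
(\pi j)^m_*V\to\pi^0_*j^m_*V\to\pi_*^{m+1}j^0_*V .
\]
The last term is zero for $m\geq2$. For $m=1$, its stalk at a closed point $b$ is $H^2_c(U_b,V)$. Let $\mathcal{L}og^N$ be the unipotent object of rank $N$ attached to $t$ (cf.\ \cite[1.6]{Ab}), with $N>\operatorname{rk}V$, and put $V_1=V\otimes\mathcal{L}og^N\supset V$. The map $H^2_c(U_b,V)\to H^2_c(U_b,V_1)$ is dual to
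\[
\Hom_{U_b}\bigl(V,(\mathcal{L}og^N)^\vee\bigr)\to\Hom_{U_b}(V,\one).
\]
This map is zero: $(\mathcal{L}og^N)^\vee$ is uniserial on $U_b$, since $dt/t\neq0$ in $H^1(U_b,\one)$, and $V$ cannot surject onto it. Therefore the image of $\pi^0_*j^m_*V$ in $\pi^0_*j^m_*V_1$ comes from $(\pi j)^m_*V_1$.

By induction, $(\pi j)_*V_1$ is a complex of constructible objects. Taking cocycles gives a map $A[-m]\to(\pi j)_*V_1$ which is surjective on $\mathscr{H}^m$. Its adjoint dies in an enlargement $V'$ of $V_1$, by \eqref{generic}. Hence $\pi^0_*j^m_*V\to\pi^0_*j'^m_*V'$ is zero. The support of $j^m_*V$ is finite over $\mathbb{A}^{d-1}$, so $j^m_*V$ is a quotient of $\pi^*\pi^0_*j^m_*V$. Only finitely many $m$ occur, and the claim follows.

Now choose an enlargement $V$ of $G$ killing $c$, and let $j_*V$ have degrees in $[0,a]$. After $a$ applications of the claim, the map $j_*V\to j'_*V'$ factors through $j'^0_*V'$, as each application lowers the top degree by one. Then $G\to j'^0_*V'$ kills $c$ and is injective on $U'$. Let $i$ be the complement of $U'$. By induction, a monomorphism $i^*G\to N$ kills $i^*c$. Take $G'=j'^0_*V'\oplus i_*N$.
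\end{proof}

\subsection{}
View $D(X)=D^{\mathrm b}(\Hol(X))$ as a stable $\infty$-category. The functors $f^*$ and $\otimes$, and their constraint isomorphisms, are obtained by composition and adjunction from closed push-forwards and $\boxtimes$, which are exact on $\Hol$. So each of them lifts individually to the $\infty$-categories. By Theorem \ref{nori} and the universal property of $D^{\mathrm b}$ \cite[\S7.4]{BCKW}, these lifts are induced by their restrictions to $\Con$. Now $X\mapsto\Con(X)$ is an ordinary pseudo-functor to abelian categories with exact tensor product. Applying $D^{\mathrm b}$ makes $X\mapsto D(X)$ a functor to symmetric monoidal stable $\infty$-categories. This is the method of \cite{T}. The other operations lift by adjunction.

\subsection{}
Any scheme $X$ is a limit of varieties $X_\lambda$ with affine transition maps. Put
\[
\Con(X)=\varinjlim\Con(X_\lambda),\qquad D(X)=\varinjlim D(X_\lambda)=D^{\mathrm b}(\Con(X)).
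\]
This extends \cite[1.4]{Ab}. Pull-backs of smooth objects are again called smooth. The functors $f^*$, $\otimes$ and, for $f$ of finite type, $f_!$ pass to the limit with their compatibilities. Their right adjoints $f_*$, $\shom$, $f^!$ exist on $\Ind D$. An ind-object is \emph{constructible} if it belongs to $D$; this is a Zariski local condition. For data defined at some stage of a projective system with affine transition maps, testing against constructible objects gives
\begin{equation}\label{cont}
f_*F=\varinjlim\mathrm{pr}_\lambda^*f_{\lambda*}F_\lambda,\qquad
\shom(F,G)=\varinjlim\mathrm{pr}_\lambda^*\shom(F_\lambda,G_\lambda).
\end{equation}

\section{Germs along a closed subscheme}\label{s2}

\subsection{}
Let $i\colon Z\to S$ be a closed immersion. Write $F^\circ$ for an object $F$ regarded in the opposite category. The functor $i^*\colon\Ind(D(S)^\op)\to\Ind(D(Z)^\op)$ has a lax symmetric monoidal right adjoint, which sends the unit to a commutative algebra $B$. As a pro-object $(P_\alpha)$ of $D(S)$, it is characterized by
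\[
\varinjlim R\!\Hom(P_\alpha,F)=R\Gamma(Z,i^*F).
\]
For any $f\colon X\to S$, put $B_X=f^*B$, and let $\MM(X)$ be the category of $B_X$-modules in $\Ind(D(X)^\op)$. We define $D_Z(X)$ to be the opposite of the category of compact objects of $\MM(X)$, and put $\rho F=B_X\otimes F^\circ$. The functor $\rho\colon D(X)\to D_Z(X)$ is symmetric monoidal, and its image generates $D_Z(X)$ as a thick subcategory. For $f$ of finite type,
\begin{equation}\label{hom}
R\!\Hom(\rho F,\rho G)=\varinjlim R\!\Hom(f^*P_\alpha\otimes F,G)=R\Gamma\bigl(Z,i^*f_*\shom(F,G)\bigr).
\end{equation}
When $S$ is local with closed point $s$, we put $D_\loc(X/S):=D_s(X)$.

\subsection{}\label{funct}
A morphism of pairs $g\colon(S',Z')\to(S,Z)$ gives a map of algebras $g^*B\to B'$. Hence a compatible morphism $X'\to X$ gives a symmetric monoidal pull-back $D_Z(X)\to D_{Z'}(X')$ commuting with $\rho$. The first three properties below follow from \eqref{hom}.
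\begin{itemize}
\item[(a)] If $X$ is of finite type over $Z$, then $\rho$ is an equivalence.
\item[(b)] If $g$ is proper, $Z'=g^{-1}Z$, and $X'=X$ is of finite type over $S'$, the pull-back is an equivalence.
\item[(c)] If $g$ is \'etale, $Z'\cong Z$, and $X'=X\times_SS'$ with $X$ of finite type, the pull-back is fully faithful.
\item[(d)] If $(X,S,Z)$ is a limit of triples $(X_\lambda,S_\lambda,Z_\lambda)$ with affine transition maps, then $B$ is the inductive limit of the pull-backs of the $B_\lambda$, and $D_Z(X)=\varinjlim D_{Z_\lambda}(X_\lambda)$.
\end{itemize}
For (d), both algebras represent $F\mapsto\varinjlim R\Gamma(Z_\lambda,F_\lambda)$, so the two categories have the same generators and the same morphisms between them.

\begin{lem}\label{six}
Assume that $D$ is stable under the six functors and has biduality on $S$-schemes of finite type, as is the case if $S$ is a variety. Then Theorem A\,(2) holds for $D_Z$. Restriction to a smaller $Z$ commutes with the six functors.
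\end{lem}

\begin{proof}
Let $g$ be a morphism over $S$. The map $R\!\Hom(M,\rho g_*G)\to R\!\Hom(g^*M,\rho G)$ is an isomorphism for $M=\rho F$ by \eqref{hom}, hence for all $M$. The objects on which an adjoint is defined form a thick subcategory. So $g^*$ has a right adjoint $g_*$, and it commutes with $\rho$. The same argument gives $\shom$, and $j_!$ for an open immersion $j$. Put $\DD=\shom(-,\rho\omega_X)$, $g_!=\DD g_*\DD$ and $g^!=\DD g^*\DD$.

All the remaining assertions say that certain maps defined by adjunction are isomorphisms. These are $\mathrm{id}\to\DD\DD$, the map $g_*\DD\to\DD g_*$ for $g$ proper, the map $g^*\otimes g^!\one\to g^!$ for $g$ smooth, the localization maps, the base change and projection maps for proper morphisms and open immersions, and the exchange maps for a smaller $Z$. Each is an isomorphism on the image of $\rho$, hence everywhere.
\end{proof}

\section{Local monodromy in several variables}\label{s3}

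\subsection{}
In this section $Y$ is a smooth variety of dimension $n$, and $j\colon U\to Y$ is the complement of a strict normal crossing divisor. Let $z\in Y$ be a closed point. We study $D_z(U)$, formed with respect to the pair $(Y,z)$.

The case $n=0$ is trivial, so let $n\geq1$. By \ref{funct}\,(c), we may pass to an \'etale neighborhood with the same residue field $k'$. Until Theorem \ref{mono}, we thus assume that $Y$ is affine over $k'$, with \'etale coordinates $x_1,\dots,x_n$ whose only common zero is $z$, and that $U$ is the locus $x_1\cdots x_r\neq0$. Let $K'$ be the unramified extension of $K$ attached to $k'$.

Let $\UU$ be the category of finite dimensional $K'$-vector spaces $W$ with commuting nilpotent endomorphisms $N_1,\dots,N_r$. We also write $W$ for the logarithmic object on $U$ with connection $d+\sum N_i\,dx_i/x_i$.

\begin{lem}\label{bound}
Let $V$ be logarithmic, with extension $E$. Then $\dim_{K'}\Hom(\one,\rho V)$ is at least the dimension of the common kernel of the residues on the fiber $E(z)$.
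\end{lem}

\begin{proof}
Lift $Y$ and its coordinates to a smooth formal scheme. Let $\mathscr{D}^\dag$ and $\mathscr{D}^\dag_{\log}$ be its rings of ordinary and logarithmic differential operators, with $p$ inverted. By \cite[\S2.2]{CT}, the holonomic module $j_*V[n]$ is the direct image of $E$ under the map forgetting the log structure. By \cite[5.22, 5.25]{C1}, its dual is
\[
Q=\mathscr{D}^\dag\otimes_{\mathscr{D}^\dag_{\log}}E^\vee .
\]
Hence $\Hom(\one,\rho V)=H^0(i_z^*j_*V)$ is dual to $H^n(i_z^!Q)=Q/(x_1,\dots,x_n)Q$.

On the open polydisk $]z[$, the log-isocrystal $E$ is isomorphic to $E(z)\otimes\mathcal{O}$ with constant residues \cite[\S3.3, \S3.6]{K1}. So a vector $e\in E(z)$ killed by the residues is the value of a horizontal section on $]z[$. This section is a continuous horizontal map $E^\vee\to\mathcal{O}(]z[)$, and thus extends to a $\mathscr{D}^\dag$-linear map $Q\to\mathcal{O}(]z[)$. Evaluation at the origin gives a linear form on $Q/(x_1,\dots,x_n)Q$ whose restriction to $E^\vee$ is $e$.
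\end{proof}

The lemma only counts morphisms. To control their composition we restrict to curves.

\begin{lem}\label{curve}
Let $\mathcal{L}$ be the full subcategory of the homotopy category of $D_z(U)$ formed by the $\rho V$ with $V$ logarithmic. Let $a=(1,a_2,\dots,a_n)$ be positive integers. There is a faithful, rank preserving, $K'$-linear tensor functor $\Phi_a$ from $\mathcal{L}$ to vector spaces with a nilpotent endomorphism, which sends $\rho W$, for $W\in\UU$, to $W$ with $N_a:=\sum_{i\leq r}a_iN_i$.
\end{lem}

\begin{proof}
Let $T$ be the smooth curve defined by $x_i=x_1^{a_i}$ for $i\geq2$. For $V$ smooth, $j_*V$ has holonomic degrees $\geq n$. By \ref{conv}\,(c), $(j_*V)|_T$ has holonomic degrees $\geq1$. So $(j^0_*V)|_T$ has no nonzero subobject supported at $z$, and it injects into the direct image of its restriction to $T\setminus z$. Apply this to $V_1^\vee\otimes V_2$ and take the stalk at $z$. We see that the pull-back $\mathcal{L}\to D_z(T\setminus z)$ is faithful.

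By \cite[Theorem 4.4]{Ab}, the morphisms between smooth objects in $D_z(T\setminus z)$ are the morphisms between the associated differential modules over the Robba ring. Logarithmic objects give unipotent modules. Hence the tensor functor $(W,N)\mapsto\rho(W,d+N\,dx_1/x_1)$ is an equivalence onto the subcategory of logarithmic objects. Let $\Phi_a$ be the pull-back followed by the inverse equivalence.
\end{proof}

\begin{thm}\label{mono}
Let $V$ be logarithmic. There are $W\in\UU$ and an isomorphism $\varphi\colon\rho W\to\rho V$ in $D_z(U)$ which induces a bijection $\Hom_\UU(\one,W)\to\Hom(\one,\rho V)$. In particular, $\rho V$ is an iterated extension of copies of $\one$.
\end{thm}

\begin{proof}
Let $A=K'[N_1,\dots,N_r]/(N_1,\dots,N_r)^m$ with $m>\operatorname{rk}V$. The functor $W'\mapsto\Hom(\rho W',\rho V)$ on finite $A$-modules is left exact, since \eqref{hom} has no negative cohomology here. So it is represented by $W:=\Hom(\rho A,\rho V)$, with a universal map $\varphi\colon\rho W\to\rho V$. Lemma \ref{bound}, applied to $A^\vee\otimes V$, gives
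\[
\dim W\geq\dim\Hom_A(A,E(z))=\operatorname{rk}V .
\]

We show that $\Phi_b(\varphi)$ is injective for every $b$. Let $e$ be the largest integer with $\bigwedge^e\varphi\neq0$. By faithfulness, $\Phi_a(\varphi)$ has rank $e$ for every $a$. The kernel $H_a$ of $\bigwedge^e\Phi_a(\varphi)$ is then a hyperplane in $\bigwedge^eW$. It is stable under the nilpotent operator $N_a$, so it contains $N_a\bigwedge^eW$. This last space is a subobject in $\UU$, because the $N_i$ commute. By faithfulness, $\bigwedge^e\varphi$ vanishes on it, so it lies in $H_b$. As $a$ varies, the $N_a$ span the same space as the $N_i$. Hence $H_b$ is stable under all the $N_i$. The same is then true of
\[
\operatorname{Ker}\Phi_b(\varphi)=\bigl\{w\in W\ \big|\ w\wedge{\textstyle\bigwedge^{e-1}}W\subset H_b\bigr\},
\]
which is to be read as $W$ if $e=0$. This kernel is thus a subobject of $W$ on which $\varphi$ vanishes. By universality it is zero.

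By the dimension bound, $\Phi_b(\varphi)$ is bijective. Treating $V^\vee$ likewise and dualizing, we get $\psi\colon\rho V\to\rho W'$ with $W'\in\UU$ and $\Phi_b(\psi)$ bijective. The determinants of $W$ and $W'$ are trivial, so $\det\psi\circ\det\varphi$ is a nonzero element of $\End(\one)=K'$. This provides an inverse of $\det\varphi$, and Cramer's rule provides one of $\varphi$. The required identities can be checked after applying $\Phi_b$.
\end{proof}

\begin{cor}\label{idem}
Let $i\colon Z\to Y$ be any closed subscheme, $V$ a logarithmic object of rank $l$, and $v\colon\one\to\rho V$ a morphism in $D_Z(U)$. Put $C(v)=\bigwedge^l\operatorname{Cone}(v)$. There is an idempotent $\varepsilon\in\End(\one)$ such that $\varepsilon v=v$ and $\varepsilon$ acts by zero on $C(v)$.
\end{cor}

\begin{proof}
Let $z\in Z$ be a closed point, and denote images in $D_z(U)$ by an index $z$. If $v_z=0$, then $C(v)_z$ has the nonzero direct summand $\one[l]$. If $v_z\neq0$, Theorem \ref{mono} identifies its cone with $\rho(W/\one)$, of rank $l-1$, so $C(v)_z=0$. Thus exactly one of $v_z$ and $C(v)_z$ is nonzero.

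For $M\in D_Z(U)$, put $\sigma M=i^*j_*M\in D_Z(Z)=D(Z)$. Checking on generators, we have
\[
R\!\Hom(\one,M)=R\Gamma(Z,\sigma M),\qquad R\!\Hom(\one,M_z)=(\sigma M)_z .
\]
Hence, for $u\colon\one\to M$, the set of $z$ with $u_z\neq0$ is the support of the image of $\one_Z\to\mathscr{H}^0\sigma M$. The support of a quotient of $\one_Z$ is closed. Indeed, it is constructible, and on a smooth curve $\one$ has no nonzero subobject supported at a point.

Apply this to $v$ and to the coevaluation $\one\to C(v)\otimes C(v)^\vee$. The two supports are complementary, so the support $Z'$ of $v$ is open and closed. Let $\varepsilon$ be its characteristic function. Since $\sigma\rho V$ has degrees $\geq0$, we get $(1-\varepsilon)v=0$. Since $\sigma(C(v)\otimes C(v)^\vee)$ vanishes on $Z'$, the idempotent $\varepsilon$ kills $C(v)$.
\end{proof}

\section{Finiteness and duality}\label{s4}

\begin{lem}\label{snc}
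Let $Y$ be a regular affine scheme, let $x_1,\dots,x_r$ define the components of a strict normal crossing divisor, and let $j\colon U\to Y$ be its complement.
\begin{enumerate}
\item If $i$ is the inclusion of $x_1=\dots=x_r=0$, then $i^!\one\cong\one[-2r]$.
\item Let $(Y,U)\to(Y_0,U_0)$ be a morphism to a pair as in \S\ref{s3}, and let $V$ be the pull-back of a logarithmic object on $U_0$. Then $j_*V$ is constructible and $\shom(j_*V,\one)=j_!V^\vee$.
\end{enumerate}
\end{lem}

\begin{proof}
By Popescu's theorem \cite{Po}, $Y$ is a limit of smooth affine varieties $Y_\lambda$. We may assume that the $x_i$ and the morphism of pairs are defined on all of them. Elements independent in $\mathfrak{m}/\mathfrak{m}^2$ at a point of $Y$ are so at its image in $Y_\lambda$. Hence the $x_i$ define a strict normal crossing divisor near the image of $Y$, and $V_\lambda$ is logarithmic there. Both assertions hold on these neighborhoods. By \eqref{cont}, it remains to see that $i^!\one$ and $j_*V_\lambda$ commute with pull-back by a transition map $h\colon Y_\mu\to Y_\lambda$, over these neighborhoods.

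Let $z$ be a closed point of the source. Near $z$ and $h(z)$, the $x_i$ vanishing at $z$ define compatible smooth maps to an affine space. Smooth base change settles the case of $i^!\one$ and $j_*\one$. Next, the exchange map $i_z^*h^*j_*M\to i_z^*j_*h^*M$ is defined and exact in $M\in D_{h(z)}(U_\lambda)$. For $M=\rho V_\lambda$, it is the stalk of the map under consideration. It is an isomorphism for $M=\one$, hence for $\rho V_\lambda$ by Theorem \ref{mono}.
\end{proof}

\subsection{}\label{geom}
From now on, schemes are of finite type over $\Sigma$ as in Theorem B. Let $X$ be integral, and let $V$ be smooth on a dense regular open subscheme $j\colon U\to X$. There are an alteration $\pi\colon X'\to X$ with $X'$ integral, a finite open covering $\{X'_a\}$ of $X'$, and factorizations
\[
X'_a\longrightarrow Y_a\xrightarrow{\ g_a\ }X
\]
of $\pi$, in which $g_a$ is dominant and generically finite, and $Y_a$ is integral and satisfies the hypotheses of Lemma \ref{snc}\,(2) for the restriction of $g_a^*V$ to some dense open subset.

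To see this, descend $V$ to a variety dominated by $X$, and apply \ref{conv}\,(d). This gives an alteration of $X$ mapping to a pair $(Y_0,U_0)$. By Gabber's weak local uniformization \cite[VII, 1.1]{ILO}, that alteration has a covering for the alteration topology by regular schemes in which the preimage of $Y_0\setminus U_0$ is a strict normal crossing divisor. Such a covering is dominated by a Zariski covering of an alteration \cite[II, 3.2.1]{ILO}.

We need one more observation, which is the core of Gabber's argument. Say that a closed subset has codimension $\geq c$ if the local rings of the ambient scheme at all its points have dimension $\geq c$.
\begin{itemize}
\item[$(*)$] Let $t\in X$ have codimension $c$, and let $T'\subset X'$ be closed of codimension $\geq c$. After shrinking $X$ around $t$, the set $T'$ is a disjoint union of closed subsets, each contained in some $X'_a$.
\end{itemize}
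Indeed, if $t'\in T'$ lies over a generization $t_1$ of $t$, the dimension inequality reads
\[
c\leq\dim\mathcal{O}_{X',t'}\leq\dim\mathcal{O}_{X,t_1}-\operatorname{tr.deg}(t'/t_1).
\]
So $t_1=t$ and $t'$ is closed in its fiber. Thus $T'$ is finite and discrete over $\operatorname{Spec}\mathcal{O}_{X,t}$, and $(*)$ follows from the properness of $\pi$.

\subsection{Proof of Theorem B: finiteness}
It suffices to treat $j_*$ for open immersions $j$. Then $f_*$ follows by compactification, $f^!$ by localization and smooth duality, and $\shom$ from the formula $\shom(u_!V,G)=u_*(V^\vee\otimes u^!G)$ for an immersion $u$ and a smooth $V$.

We use induction on the dimension $d$ of the target $X$. If $V$ is smooth on a regular open $U$ and $i$ is a nowhere dense closed immersion into $U$, then $i^!V$ is constructible: stratify by regular subschemes, and use Lemma \ref{snc}\,(1) and induction. Hence shrinking $U$ changes $j_*V$ only by a constructible object. Moreover, it suffices to treat pairs $(X,V)$ as in \ref{geom}. For a general $M$ on $U$, choose a dense regular open $u\colon U_1\to U_{\mathrm{red}}$ on which $M$ has smooth cohomology. The special case shows that $u_*u^*M$ and $j_*u_*u^*M$ are constructible, and the cone of $M\to u_*u^*M$ is covered by induction.

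We now show, by induction on $c$ and for all such $(X,V)$ with $\dim X\leq d$, that $j_*V$ is constructible outside a closed subset $T$ of codimension $\geq c$. The case $c=0$ is empty, and $c=d+1$ is our goal. Since $T$ has finitely many points of codimension $c$, to pass from $c$ to $c+1$ it is enough to prove constructibility near each of them. Let $t$ be one.

Take the diagram of \ref{geom}, and shrink $U$ so that $\pi$ is, over $U$, a composite of a finite universal homeomorphism and a finite \'etale map. Write $j'$ and $j_a$ for the base changes of $j$ to $X'$ and $Y_a$, and keep the letter $V$ for its pull-backs. The natural map $j_*V\to\pi_*j'_*V$ is split injective. Its adjoint
\[
\beta\colon\pi^*j_*V\to j'_*V
\]
factors on $X'_a$ through the pull-back of $j_{a*}V$, which is constructible by Lemma \ref{snc}.

By induction on $c$, the object $j'_*V$ is constructible outside a closed subset $i\colon T'\to X'$ of codimension $\geq c$. Shrink $X$ as in $(*)$. Then $i^*\beta$ factors through a constructible object. In the Verdier quotient $\Ind D(X)/D(X)$, the map $\pi_*j'_*V\to\pi_*i_*i^*j'_*V$ is an isomorphism, while its composite with the split injection from $j_*V$ is zero. So $j_*V$ vanishes in the quotient, that is, it is constructible.

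\subsection{Proof of Theorem B: duality}
Put $\DD=\shom(-,\omega_X)$. By Lemma \ref{snc}\,(1), the object $\omega$ is locally a shift of $\one$ on a regular scheme. By induction on the dimension, it suffices to prove biduality for $j_!$ of a smooth object in the situation of \ref{geom}, and we may shrink $U$ freely. Since $\DD j_!=j_*\DD$, this amounts to the vanishing of
\[
\Delta_X:=\operatorname{Cone}\bigl(j_!\DD V\to\DD j_*V\bigr)
\]
for all smooth $V$. We have $\Delta_{Y_a}=0$ by Lemma \ref{snc}\,(2).

We run the same induction on $c$, so that $\Delta_{X'}$ is supported on a set $T'$ as in $(*)$. Consider
\[
\gamma\colon\DD j'_*V\xrightarrow{\ \DD\beta\ }\pi^!\DD j_*V\longrightarrow\pi^!\Delta_X .
\]
Its target vanishes over $U$, so it factors uniquely through a map $\bar\gamma\colon\Delta_{X'}\to\pi^!\Delta_X$. On $X'_a$, the map $\gamma$ factors through the $!$-pull-back of a map $\DD j_{a*}V=j_{a!}\DD V\to g_a^!\Delta_X$, which is necessarily zero. Hence $\bar\gamma$ vanishes on each $X'_a$, and by $(*)$ it vanishes. By adjunction, the composite
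\[
\DD\pi_*j'_*V\to\DD j_*V\to\Delta_X
\]
is zero. The first arrow is split surjective, and the second is an isomorphism over $X\setminus U$. Therefore $\Delta_X=0$ near $t$. \qed

\section{The t-structures}\label{s5}

In this section $S$ is local, $Z=s$ is its closed point, and we write $D_\loc(X)$ for $D_\loc(X/S)$. The constructible t-structure induces one on $\Ind(D(X)^\op)$, with heart $\Ind(\Con(X)^\op)$.

\begin{lem}\label{discrete}
The algebra $B$ lies in the heart.
\end{lem}

\begin{proof}
By \ref{funct}\,(d), we may assume that $S$ is a localization of a variety. Lifting a transcendence basis of $k(s)$ gives a map $\pi\colon S\to\kappa=\operatorname{Spec}k(t_1,\dots,t_e)$ whose restriction $\nu\colon s\to\kappa$ is finite. Let $F\in\Con(S)$ and $m>0$. A class in $H^m(s,i^*F)$ is a map $(\nu_*i^*F)^\vee\to\one[m]$ in $D(\kappa)$. By Theorem \ref{nori}, it is killed by a monomorphism $\one\to W$. By the projection formula, the class is then killed by the monomorphism $F\to F\otimes\pi^*W$.

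Thus $F\mapsto\Hom(F^\circ,B[m])=H^m(s,i^*F)$ vanishes for $m<0$ and is effaceable for $m>0$. The same holds for $\mathscr{H}^0B$ in place of $B$, by Theorem \ref{nori}. The map $\mathscr{H}^0B\to B$ induces an isomorphism of these $\delta$-functors in degree zero, hence in all degrees.
\end{proof}

Consequently $\MM(X)$ has a t-structure whose heart is the abelian category of $B_X$-modules. Pull-backs over $S$ are exact for it, and $\rho(\Con(X))$ lies in the heart. We must show that truncations preserve compact objects.

Call an object of $D_\loc(X)$ \emph{lisse} if it is a direct summand of an iterated extension of objects $\rho V[m]$, with $V$ smooth and $m\geq0$, and also of one with $m\leq0$. Lisse objects are dualizable and lie in the heart. They are stable under duals, tensor products and pull-backs.

\begin{prop}\label{point}
Let $x\to S$ be a morphism from the spectrum of a field. The finitely presented $B_x$-modules form an abelian subcategory of the heart of $\MM(x)$, and they are all lisse. If $S$ is admissible and $x$ is a point of an $S$-scheme of finite type, they have finite length.
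\end{prop}

\begin{proof}
A finitely generated ideal $J\subset B_x$ is the image of a map $B_x\otimes V^\circ\to B_x$, that is, of a morphism $v\colon\one\to\rho V$ in $D_\loc(x)$. We first show that $J$ is generated by an idempotent.

By \ref{funct}\,(d), $v$ is defined in some $D_{Z_0}(U_0)$. Here $U_0\to S_0\supset Z_0$ are varieties, $U_0$ is smooth, and $V$ is smooth on it. Compactify $U_0$ over $S_0$ and apply \ref{conv}\,(d). We get a pair $(Y,U)$ as in \S\ref{s3}, with $Y$ proper over $S_0$, with $U\to U_0$ surjective, and with $V$ logarithmic on $U$. By \ref{funct}\,(b), Corollary \ref{idem} applies to the pull-back of $v$. Choose a finite extension $y$ of $x$ mapping to $U$, and let $\varepsilon$ be the resulting idempotent of $B_y$. The equality $\varepsilon v=v$ gives $J_y\subset\varepsilon B_y$. After extending scalars to $B_y/J_y$, the map $v$ is zero, so a shift of $B_y/J_y$ is a direct summand of $C(v)$. Hence $\varepsilon$ kills $B_y/J_y$, and $J_y=\varepsilon B_y$. The equality $J+\operatorname{Ann}(J)=B$ descends along the exact faithful pull-back from $x$ to $y$. This proves the assertion.

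Let $\varphi\colon B_x\otimes V_1^\circ\to B_x\otimes V_0^\circ$ be a map of modules. Its ideals of minors, defined by means of $\bigwedge^m\varphi$, are generated by idempotents. The category $\Con(x)$ has a fiber functor over a field \cite[7.1]{De}. After applying it, $\varphi$ has locally constant rank, so its kernel and cokernel become finitely generated projective modules. It follows that finitely presented modules are stable under kernels, flat and dualizable in the abelian category of $B_x$-modules.

Next we show that $N=\operatorname{Coker}\varphi$ is lisse. By \ref{funct}\,(d), we may assume that $k(x)$ is finitely generated over $k$. Indeed, extension of scalars from a finite stage is right exact and preserves lisse objects. For any module $N'$ in the heart,
\[
\operatorname{Ext}^m_{B_x}(N,N')=\operatorname{Ext}^m_{\Ind(\Con(x)^\op)}(\one,N^\vee\otimes_{B_x}N').
\]
This is an inductive limit of groups $H^m(x,V)$, so it vanishes for $m>2\operatorname{tr.deg}(k(x)/k)$. Therefore $N$ is a direct summand of a long enough truncation of a resolution by modules $B_x\otimes V^\circ$. The same holds for the coresolution obtained by dualizing a resolution of $N^\vee$. So $N$ is lisse.

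For the last assertion, it suffices to show that $\End(\one)$ has finitely many idempotents, since the ranks on the corresponding factors then bound the length. Let $u\colon U\to S$ be a regular dense open subscheme of the closure of $x$. By Lemma \ref{snc}\,(1), $u^0_*\one$ does not change when $U$ shrinks. Hence $\End(\one)=H^0(s,i^*u^0_*\one)$. By Theorem B, this algebra is finite dimensional over the field $H^0(s,\one)$.
\end{proof}

\subsection{Proof of Theorem A: parts 1, 2, 4 and 5}
Let $S$ be admissible. Parts 1 and 2 follow from \eqref{hom}, Theorem B and Lemma \ref{six}. The completion of $S$ is a limit of smooth affine $S$-schemes \cite{Po}. By smooth base change and \eqref{cont}, pull-back to it commutes with $f_*\shom$. This gives part 5.

Let $M\in D_\loc(X)$, and let $\eta$ be a generic point of $X$. By Proposition \ref{point}, $M_\eta$ is a finite iterated extension of shifts of its cohomology objects, and these are lisse. By \ref{funct}\,(d), this description spreads to an open neighborhood $U$ of $\eta$. So the cohomology objects of $M$ in $\MM(X)$ are lisse on $U$. They are compact on $X\setminus U$ by noetherian induction. The functors $j_!$ and $i_*$ extend to modules by the projection formula, and preserve compact objects. The localization triangle then shows that the cohomology objects are compact on $X$. We obtain a bounded t-structure on $D_\loc(X)$, with heart $\Con_\loc(X)$, in which every object is generically lisse. Pull-backs are exact, and the pull-backs to the points of $X$ are conservative. Hence $\otimes$ is exact.

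In $\MM(X)$, a compact object $N$ of the heart is a quotient of some $B_X\otimes F^\circ$ with $F\in\Con(X)$. For $N'$ in the heart and $m>0$, a class $N\to N'[m]$ restricts to a class $F^\circ\to N'[m]$. By Theorem \ref{nori}, the latter is killed by an epimorphism $F'^\circ\to F^\circ$. Thus $D_\loc(X)=D^{\mathrm b}(\Con_\loc(X))$ by \cite[3.1.16]{BBD}.

\subsection{Proof of Theorem A: part 3}
For $x\in X$, define $\delta(x)$ by $i_x^!\omega_X\cong\one[2\delta(x)]$. For Abe's bases, we shift $\omega_S$ so that $\delta(x)=\operatorname{tr.deg}(k(x)/k)$. Put
\begin{align*}
{}^{\mathrm h}D^{\leq0}&=\{M\mid i_x^*M\text{ has degrees }\leq-\delta(x)\text{ for all }x\},\\
{}^{\mathrm h}D^{\geq0}&=\{M\mid i_x^!M\text{ has degrees }\geq-\delta(x)\text{ for all }x\}.
\end{align*}
Duality exchanges these subcategories, since the dual of a lisse object is lisse. Let $U$ be regular and irreducible, with generic point $\eta$, and put $d=\delta(\eta)$. For $N$ lisse on $U$,
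\begin{equation}\label{purity}
i_x^!N=i_x^*N[-2(d-\delta(x))].
\end{equation}
So $N[d]$ belongs to both subcategories, with strict inequalities at all $x\neq\eta$.

We check the axioms by noetherian induction. A map from $M\in{}^{\mathrm h}D^{\leq0}$ to $M'\in{}^{\mathrm h}D^{\geq1}$ vanishes at a generic point, hence on a nonempty open subset. It thus comes from a map $i^*M\to i^!M'$ on the complement, which is zero by induction. Given any $M$, choose an open $U$ as above on which its cohomology is lisse. Glue the constructible t-structure of $U$, shifted by $d$, with the t-structure given by induction on $X\setminus U$ \cite[1.4.10]{BBD}. By \eqref{purity}, the truncations of $M$ for the glued t-structure lie in ${}^{\mathrm h}D^{\leq0}$ and ${}^{\mathrm h}D^{\geq1}$. So we have a t-structure, and the same induction shows it is bounded.

Let $M_1\subset M_2\subset\dots\subset M$ be a chain in the heart. It becomes stationary at a generic point $\eta$, by Proposition \ref{point}. Passing to a quotient, we may assume that all the $M_n$ vanish at $\eta$. Choose $U\ni\eta$ as above with $M|_U[-d]$ lisse. By \eqref{purity}, $M|_U$ has no nonzero subobject vanishing at $\eta$. Hence the $M_n$ are subobjects of ${}^{\mathrm h}\mathscr{H}^0i^!M$ on $X\setminus U$, and the chain is stationary by induction. The heart is thus noetherian, and by duality artinian.

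Finally, for Abe's bases, objects of $\Hol(X)$ satisfy both pointwise conditions, by \ref{conv}\,(b),\,(c) and duality. So $\rho(\Hol(X))$ lies in the heart. By \eqref{hom}, this full subcategory is $\Loc(X/S)$ of \cite[Definition 4.1]{Ab}. \qed

\section{The category $\Loc$}\label{s6}

\begin{lem}\label{abelian}
Let $S$ be one of Abe's bases, and let $X$ be integral with generic point $\xi$. If $\Loc(X/S)$ is abelian, every object of $\Con_\loc(\xi)$ is of the form $\rho V$.
\end{lem}

\begin{proof}
By Proposition \ref{point} and duality, every $M\in\Con_\loc(\xi)$ is both a kernel and a cokernel of maps between objects of the form $\rho V$. Write $M=\operatorname{Coker}(\rho V_1\to\rho V_0)$, spread the map to an affine open $j\colon U\to X$ on which the $V_i$ are smooth, and put $d=\delta(\xi)$. Let $C$ be the cokernel of $j_*V_1[d]\to j_*V_0[d]$ in $\Loc(X/S)$. Testing against direct images of smooth objects on smaller affine open subsets, we see that the natural map $M\to\rho C_\xi[-d]$ induces a bijection on morphisms into every $\rho W$. It then does so for kernels of maps between such objects, so it is an isomorphism.
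\end{proof}

\subsection{Proof of Theorem C: traits}
Let $S$ be the henselization of a smooth curve at a closed point, with generic point $j\colon\eta\to S$. By \cite[Theorem 4.4]{Ab}, $\Loc(S/S)$ is Crew's category, and in particular it is abelian. Let $M\in\Hol_\loc(S/S)$. By Lemma \ref{abelian}, $j^*M=\rho V[1]$. The object $M$ is glued from $j^*M$ and $i^*M$ by a morphism in $D_\loc(s)=D(s)$. Hence $M=\rho F$ for some $F\in D(S)$, which may be taken holonomic since $\rho$ is t-exact. So $\Hol_\loc(S/S)=\Loc(S/S)$.

Let $\widehat S$ be the completion, with generic point $\widehat\eta$. The pull-back $D_\loc(S/S)\to D_\loc(\widehat S/\widehat S)$ is t-exact and fully faithful. Let $V\in\Con(\widehat\eta)$. Descend $V$ to a variety, compactify it, and apply \ref{conv}\,(d). By the valuative criterion, the normalization of $\widehat S$ in some finite extension $\pi\colon\eta'\to\widehat\eta$ maps to a pair on which $V$ is logarithmic. By Theorem \ref{mono} and \ref{funct}\,(b), $\pi^*\rho V$ is an iterated extension of copies of $\one$. Thus $\rho V$ lies in the thick subcategory generated by $\pi_*\one$. As $\pi$ is defined over $\eta$, the object $j_!\rho V$ is in the essential image. Together with the objects supported at $s$, these generate, so the pull-back is an equivalence.

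\subsection{Proof of Theorem C: an elliptic curve}
Let $k$ be finite. Take a non-isotrivial elliptic curve over a smooth curve, and let $f\colon X\to S$ be its restriction to the henselization at a closed point. The object $H=(f^1_*\one)_\eta$ is irreducible in $\Con(\eta)$, because its monodromy group on every \'etale neighborhood is $\mathrm{SL}_2$ \cite[\S4]{Cr1}.

By \eqref{hom}, a nonzero class in $H^1(X_s,\one)$ defines an extension
\[
0\to\one\to M\to\one\to0
\]
in $\Con_\loc(X/S)$. Its connecting map gives a monomorphism $h\colon\one\to\rho H$ over $\eta$.

Suppose that $\Loc(X/S)$ is abelian. By Lemma \ref{abelian}, $M|_U\cong\rho V$ for a smooth $V$ on a dense open subscheme $g\colon U\to\eta$ of $X_\eta$. The functor $\rho$ is exact, commutes with $g_*$, and is faithful at generic points. Put $\chi_1=g^0_*V$. Since $H\subset g^1_*\one$ and $h$ is injective, $\rho\chi_1=g^0_*M=\one$. So $g^*\chi_1$ is a subobject of $V$, and $\chi_2=g^0_*(V/g^*\chi_1)$ also satisfies $\rho\chi_2=\one$. The connecting map $\chi_2\otimes\chi_1^\vee\to g^1_*\one$ becomes $h$ after applying $\rho$. Its image is therefore a subobject of rank one of $H$ in $\Con(\eta)$, a contradiction. \qed

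\end{document}
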